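\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Convergence in capacity, Green functions\\
and Kobayashi completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper answers three questions about bounded pseudoconvex domains
$\Omega\subset\C^n$. They concern the pluricomplex Green function
$g_\Omega(z,w)$, and the analytic discs through $w$, as $w$ approaches the
boundary.

Our point of departure is convergence in capacity. Xing [X] introduced this
notion, and Cegrell [C] showed that on a hyperconvex domain the Monge-Amp\`ere
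operator respects it, for sequences in his class $\mathcal F$ with a common
minorant in $\mathcal F$. Green functions are basic members of $\mathcal F$. An
inequality of B{\l}ocki [B1], applied as in [BP], gives
$$\mathrm{cap}(\{z\in K: g_\Omega(z,w)<-\delta\})\le
C_n\delta^{-n}|h_K^*(w)|,\qquad K\subset\subset\Omega,\ \delta>0 .$$
So on a hyperconvex domain $g_\Omega(\cdot,w)\to0$ in capacity as
$w\to\partial\Omega$.

The first question is which domains this theory covers. A bounded pseudoconvex
domain is hyperconvex if its boundary is $C^2$ [DF], $C^1$ [KR], Lipschitz [D],
log-Lipschitz [AHP] or H\"older continuous [Ch]. The case of a merely continuous
boundary was left open.

\begin{theorem}\label{A}
Every bounded pseudoconvex domain in $\C^n$ with continuous boundary is
hyperconvex.
\end{theorem}

The second question is whether the Green functions of a hyperconvex domain tend
to zero at every point, as they do when $n=1$. Carlehed, Cegrell and Wikstr\"om
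[CCW] showed that their upper limit is zero outside a pluripolar set. Locally
uniform convergence is known under further assumptions [Co], [B3], and Herbort
[H] proved it for pseudoconvex domains with $C^2$ boundary. In general,
convergence in capacity cannot be improved to pointwise convergence.

\begin{theorem}\label{B}
For every $n\ge2$ there are a bounded hyperconvex domain $\Omega\subset\C^n$
containing $0$ and points $w_j\in\Omega$, converging to a boundary point, such
that
$$g_\Omega(0,w_j)<-\tfrac12\quad\text{for all }j.$$
\end{theorem}

If the boundary is smooth, Herbort's theorem implies that a single analytic disc
needs a large Poincar\'e distance to join a fixed point to a point near the
boundary. The third question is whether the same holds for chains of discs. This
is the long-standing problem whether every smoothly bounded pseudoconvex domain
is Kobayashi complete; see [JP]. Rosay [R] found an incomplete taut domain, and
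Sibony (see [JP]) an incomplete pseudoconvex domain which is smooth except at one
point. Forn{\ae}ss and Lee [FL] showed that on a smooth pseudoconvex domain in
$\C^3$ the Kobayashi metric in the normal direction can be of smaller order than
the inverse boundary distance along a sequence of points. Our main result is that
completeness itself fails.

\begin{theorem}\label{K}
For every $n\ge3$ there is a bounded pseudoconvex domain in $\C^n$ with
$C^\infty$ boundary which is not complete for the Kobayashi distance. It has a
plurisubharmonic defining function.
\end{theorem}

We do not decide the completeness problem for $n=2$ or for domains of finite
type. We know of no earlier solution to any of the three questions, though we
cannot rule out very recent independent work.

Several ideas are borrowed. Lemma \ref{ellipse} is a geometric form of the cross
theorem of Bernstein and Siciak [S], and the passage from local to global in
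Theorem \ref{A} is a variant of a result in [KR]. Discs passing many times
through the pole are familiar from Poletsky's work [P]. Chains of discs of finite
total length go back to the examples of Rosay and Sibony, and the use of a domain
$\re s+\phi<0$ with $\phi$ prescribed on a singular curve to [FL]. Both of our
examples exploit that the values of a plurisubharmonic function on a curve can be
altered while changing it very little outside a set of small capacity.

The terminology is as follows; for $\mathcal F$, the capacity and the relative
extremal function $h_K^*$ we refer to [C]. A bounded domain is hyperconvex if it
carries a negative plurisubharmonic function tending to $0$ at the boundary. Such
a function can then be chosen continuous [B2]. The boundary is continuous if
locally, in suitable real affine coordinates, the domain is the set above the
graph of a continuous function. The Green function $g_\Omega(\cdot,w)$ is the
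largest negative plurisubharmonic function which is at most $\log|z-w|+O(1)$ near
$w$. The Kobayashi distance $k_\Omega$ is the largest pseudodistance for which no
holomorphic map from the unit disc $\D$, with its Poincar\'e distance, into
$\Omega$ increases distances.

\section{Proofs}

The proofs of the three theorems are independent of each other.

\begin{lemma}\label{ellipse}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain, $D\subset\Omega$ an
open set and $\nu\ne0$ a vector such that $z+t\nu\in\Omega$ for $z\in D$ and
$0\le t\le1$. Then there is a negative plurisubharmonic function $u$ on $D$ such
that $u(z)\ge-2\sqrt t$ whenever $t>0$ and $z-t\nu\notin\Omega$.
\end{lemma}

\begin{proof}
The function $J(s)=(s+1)^2/(4s)$ maps the unit circle onto $[0,1]$. For $z\in D$
let $R(z)$ be the supremum of all $r$ such that $z+J(s)\nu\in\Omega$ for
$1\le|s|<r$. Then $1<R(z)<+\infty$. Put $u=-\log R$.

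Let $B\subset\subset D$ be a ball. The open set
$$W=\{(z,s)\in B\times(\C\setminus\{0\}): z+J(s)\nu\in\Omega\}$$
is pseudoconvex and contains $B\times\{1\le|s|<r\}$ for some $r>1$. The set
$W'=W\cup(B\times\D)$ agrees with $W$ where $|s|>1$ and with $B\times\C$ where
$|s|<r$. It is therefore locally pseudoconvex, hence pseudoconvex. Since $R(z)$
is the distance from $(z,0)$ to $\partial W'$ in the $s$-direction, $u$ is
plurisubharmonic on $B$ by the theorem of Hartogs.

Finally, $J(-e^r)=-\sinh^2(r/2)$. So if $z-t\nu\notin\Omega$ and
$t=\sinh^2(r/2)$ with $r>0$, then $\log R(z)\le r\le2\sqrt t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $q\in\partial\Omega$. As the boundary is a continuous graph near $q$, there
are a neighbourhood $U_q$ of $q$ and a vector $\nu$ such that Lemma \ref{ellipse}
applies to $D=\Omega\cap U_q$, and $q-t\nu\notin\bar\Omega$ for $0<t\le1$. For
each such $t$ we have $z-t\nu\notin\Omega$ when $z$ is close to $q$. Hence the
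lemma gives a negative plurisubharmonic function $u_q$ on $\Omega\cap U_q$ with
$u_q(z)\to0$ as $z\to q$.

Fix an open ball $B\subset\subset\Omega$, and let $h$ be the largest negative
plurisubharmonic function on $\Omega$ with $h\le-1$ on $B$. Then $h\ge-1$. We
must show that $\sigma=\liminf_{z\to\partial\Omega}h(z)$ is zero.

Suppose $\sigma<0$. The function $h_*(x)=\liminf_{z\to x}h(z)$ is lower
semicontinuous on $\partial\Omega$, so $F=\{h_*=\sigma\}$ is compact and
nonempty. Choose $q\in F$ with $|q|$ maximal, so that
$2\re\langle x-q,q\rangle\le-|x-q|^2$ for $x\in F$. Take a ball
$U\subset\subset U_q$ with centre $q$ and radius $r$, disjoint from $B$, and put
$$\ell(z)=\re\langle z-q,q\rangle+r^2/4 .$$
Then $\ell(q)>0$, and $\ell<0$ on $F\cap\partial U$. On the compact set
$\partial\Omega\cap\partial U\cap\{\ell\ge0\}$ the function $h_*-\sigma$ has a
positive lower bound. So for small $\ve>0$ we have $\sigma+\ve\ell<h_*$ on
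$\partial\Omega\cap\partial U$, and also $\sigma+\ve\ell<0$ on $U$.

It follows that $\sigma+\ve\ell<h$ on $\Omega\cap N$ for some open set
$N\supset\partial\Omega\cap\partial U$. The set
$(\Omega\cap\partial U)\setminus N$ is compact, and $u_q$ is bounded away from
zero near it. Thus, for large $M$,
$$\psi=\sigma+\ve\ell+Mu_q\le h\quad\text{near }\Omega\cap\partial U .$$
The function equal to $\max(h,\psi)$ on $\Omega\cap U$ and to $h$ elsewhere
competes in the definition of $h$. Hence $\psi\le h$ on $\Omega\cap U$, and
$h_*(q)\ge\sigma+\ve\ell(q)>\sigma$. This contradicts $q\in F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
It suffices to treat $n=2$, since for larger $n$ we can take the product with a
polydisc. We write points as $(z,y)$ and put $t=\log|z|$. Where $t\le-1$ we also
put $v=\log|y|-\log|z-\frac12|$.

\smallskip\noindent\emph{Step 1: the curves.}
For $j\ge1$ let $\ve_j=2^{-j}$, $N_j=100/\ve_j$, $b_j=\frac12+1/N_j$,
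$w_j=(b_j,0)$ and
$$f_j(\xi)=\big(\xi^{N_j},\,e^{-5\ve_j/2}\,\xi\,(\xi^{N_j}-b_j)\big),
\qquad\xi\in\D .$$
This disc has centre $0$ and passes $N_j$ times through $w_j$. Its image is the
zero set in $\{|z|<1\}$ of
$$Q_j=c_j\big(y^{N_j}-e^{-250}z(z-b_j)^{N_j}\big),$$
where $c_j>0$ is chosen so that $|Q_j|\le1$ for $|z|\le1$, $|y|\le2$. The shells
$$S_j=\{t\le-1,\ -3\ve_j<v<-2\ve_j\}$$
have disjoint closures. For $t\le-1$ we have $|z-\frac12|>\frac18$, so on this
part of $f_j(\D)$, apart from the origin,
$$|v+\tfrac52\ve_j-t/N_j|\le16/N_j .$$
Hence $v<0$ there, and the curve lies in $S_j$ for $-7\le t\le-1$.

Note also that $Q_j(b,0)\ne0$ for $\frac12\le b\le b_{j+1}$, and that
$|Q_j|\to+\infty$ as $y\to\infty$, uniformly for $|z|\le1$. So we can choose
$\alpha_j,r_j\in(0,1)$ such that $|Q_j|\ge\alpha_j$ on each of the sets
\begin{equation}\label{three}
\begin{gathered}
\{-7\le t\le-1\}\setminus S_j,\qquad\{|z|\le1,\ |y|\ge2\},\\
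\{|z-b_l|\le r_j,\ |y|\le r_j\}\quad(l>j).
\end{gathered}
\end{equation}
Define $\eta_j$ by $\eta_j|\log\alpha_j|=2^{-j}/10$, and take $\lambda_j$ so
large that
$$\lambda_j\ge|\log\alpha_j|+2,\qquad
\eta_j\lambda_j\ge\max\big(5,\log(2/r_j)\big).$$

\smallskip\noindent\emph{Step 2: the domain.}
On $\{t<-1,\ v<0\}$ put
$$\phi=t+5+\sum_j\eta_j\log|Q_j|,\qquad u_0=\max(v,\phi,-1).$$
A compact subset of $\{-7<t<-1,\ v<0\}$ meets only finitely many shells, so a
tail of the series converges uniformly on it. Also $\phi\le-1$ for $t\le-6$.
Hence $u_0$ is continuous and plurisubharmonic. By \eqref{three},
\begin{equation}\label{lid}
\phi>0\quad\text{on }\{-4\le t<-1,\ v<0\}\setminus\bigcup_jS_j .
\end{equation}
For $z\ne0$ put
$$\psi_j=\max\Big(\ve_jt,\ \ \log|Q_j|+\lambda_j(2t+5),\ \
\max_{i<j}\big(-\lambda_i-\log|Q_i|\big)\Big).$$
This function is continuous with values in $(-\infty,+\infty]$, and
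plurisubharmonic where it is finite. Let $\Omega^*$ be the union of the following
open sets, and define $u$ on each of them as indicated:
\begin{align*}
D_0&=\{t<-3,\ v<0,\ u_0<0\}, & u&=u_0,\\
D_j&=S_j\cap\{-4<t<-1,\ \max(u_0,\psi_j)<0\}, & u&=\max(u_0,\psi_j),\\
E_j&=\{t>-2,\ \psi_j<0\}, & u&=\psi_j .
\end{align*}

We check that these definitions agree. On $S_j\cap\{-4<t<-3\}$ the first entry of
$\psi_j$ is less than $-3\ve_j$ and the others are at most $-2$, so
$\psi_j\le v\le u_0$. Together with \eqref{lid} this shows that $D_0$ and
$\bigcup_{j\ge1}D_j$ coincide where $-4<t<-3$, with the same function $u$.

On $E_j$ we have $|z|<1$ and $|Q_j|<e^{-\lambda_j}<\alpha_j$. Therefore $|y|<2$
on $E_j$, and $E_j\cap\{t<-1\}\subset S_j$. On the latter set
$$v<-2\ve_j<\psi_j,\qquad\phi\le4-\eta_j\lambda_j\le-1<\psi_j .$$
So $E_j$ and $D_j$ coincide where $-2<t<-1$, with the same function $u$. The
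$E_j$ are pairwise disjoint, because $|Q_j|>e^{-\lambda_j}$ on $E_l$ for $l>j$.
Thus $\Omega^*$ is bounded and $u$ is a negative continuous plurisubharmonic
function on it.

Let $\ve>0$. Since $u\ge-4\ve_j$ on $D_j\cup E_j$, the set $\{u\le-\ve\}$ meets
only finitely many of these pieces. It is therefore the union of
$$\{t\le-\tfrac72,\ v\le-\ve,\ u_0\le-\ve\}$$
and finitely many of the sets
$$\bar S_j\cap\{-\tfrac72\le t\le-\tfrac32,\ \max(u_0,\psi_j)\le-\ve\},
\qquad\{t\ge-\tfrac32,\ \psi_j\le-\ve\}.$$
Here \eqref{lid} allows us to write $\bar S_j$ for $S_j$. All these sets are
compact. Hence the component $\Omega$ of $\Omega^*$ containing $0$ is
hyperconvex.

\smallskip\noindent\emph{Step 3: the Green function.}
Fix $j$ and let $\Delta=\{|\xi|^{N_j}\le e^{-1}\}$. On $f_j(\Delta)$ we have
$v<0$ and $Q_j=0$. Where $t>-4$, this set lies in $S_j$, so that
$|Q_i|\ge\alpha_i$ for $i<j$ and $\psi_j<0$. Thus $f_j(\Delta)\subset\Omega$, and
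the set
$$\Delta\cup\{\xi\in\D\setminus\Delta:\psi_j(f_j(\xi))<0\}$$
is open. Let $\Sigma$ be its component containing $\Delta$. Then
$f_j(\Sigma)\subset\Omega$. Put
$$G(\xi)=\log\left|\frac{\xi^{N_j}-b_j}{1-b_j\xi^{N_j}}\right| .$$
Let $\gamma=g_\Omega(f_j(\cdot),w_j)$ if $w_j\in f_j(\Sigma)$, and $\gamma=0$
otherwise. In both cases $\gamma-G$ extends to a subharmonic function on
$\Sigma$, since the zeros of $\xi^{N_j}-b_j$ are simple and are mapped to $w_j$.
Consider
$$H=\gamma-G+\sum_{i<j}\eta_i\log|Q_i\circ f_j| .$$
On the unit circle $G=0$, so $\limsup H\le0$ there. At a point of
$\partial\Sigma\cap\D$ we have $|Q_i\circ f_j|\le e^{-\lambda_i}<\alpha_i$ for
some $i<j$. Since $|y|\le|z-b_j|$ on the curve, \eqref{three} gives $|z-b_j|>r_i$
at such a point. Then $-G\le\log(2/r_i)\le\eta_i\lambda_i$, and again
$\limsup H\le0$. By the maximum principle, $H\le0$ on $\Sigma$.

On $\partial\Delta$ we have $|Q_i\circ f_j|\ge\alpha_i$ for $i<j$, so
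$\gamma-G\le1/10$ there. The maximum principle on $\Delta$ now gives
$$\gamma(0)\le\log b_j+\tfrac1{10}<-\tfrac12 .$$
In particular $\gamma\not\equiv0$. Thus $w_j\in\Omega\cap E_j$ and
$g_\Omega(0,w_j)<-\frac12$. Finally $u(w_j)\ge\ve_j\log b_j\to0$, so the limit
$(\frac12,0)$ of $w_j$ lies on $\partial\Omega$.
\end{proof}

We turn to Theorem \ref{K}. The chain will lie over a staircase of horizontal and
vertical discs in $\C^2$. Along each horizontal disc the defining function has a
narrow well at the point of entry, so the distance to the boundary drops by a
large factor within a short Poincar\'e distance. The next two lemmas produce such
a well without disturbing the other discs.

From now on $m$ is a large integer, $R=2^m$ and $L=m^3$. The letter $C$ denotes
absolute constants.

\begin{lemma}\label{well}
There are a polynomial $h$ and a continuous subharmonic function $p$ on $\C$ such
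that
\begin{itemize}
\item[(i)] $h(1)=L$ and $h(\frac12)=0$;
\item[(ii)] $|h|+|p|<e^{Cm^2}$ and $p\le\re h+Cm^2$ for $|z|\le4R$;
\item[(iii)] $p(z)=0$ if $|z|\le\frac23$, and if $|z-2^i|\le e^{-m^4}$ for some
integer $i$ with $0\le i\le m+2$.
\end{itemize}
\end{lemma}

\begin{proof}
The function
$$P_0(\zeta)=L\re\zeta+\log|\zeta-1|+\log|L\zeta|+3$$
is positive on the circles $|\zeta|=1/L$ and $|\zeta-1|=\frac12$. Let
$P=\max(P_0,0)$ inside these circles and $P=P_0$ elsewhere. Then $P$ is
continuous and subharmonic. It vanishes for $|\zeta|\le L^{-2}$ and for
$|\zeta-1|\le e^{-2L}$, and
$$-L|\zeta|\le P(\zeta)\le L\re\zeta+\log L+2\log(1+|\zeta|)+3 .$$
Put
$$A(z)=z^m(2z-1)\prod_{i=1}^{m+2}\frac{2^i-z}{2^i-1},\qquad h=LA,\qquad
p=P\circ A .$$
Then (i) holds. We have $|A|+|A'|\le e^{Cm^2}$ for $|z|\le5R$, which gives (ii).
For $|z|\le\frac23$ we have $|A|\le C(2/3)^m\le L^{-2}$. If
$|z-2^i|\le e^{-m^4}$ and $0\le i\le m+2$, then $|A(z)-A(2^i)|\le e^{-2L}$, and
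$A(2^i)$ is $0$ or $1$. This proves (iii).
\end{proof}

\begin{lemma}\label{block}
Let $h$ be as in Lemma \ref{well}. There is a smooth plurisubharmonic function
$\Psi$ on $\C^2$ such that
\begin{itemize}
\item[(a)] $\Psi(z,1)\le\re h(z)+Cm^2$ for $|z|\le R$;
\item[(b)] if $i\le L$ is an integer and $|\zeta|\le R\max(1,2^i)$, then
$\Psi(2^i,\zeta)=0$, and also $\Psi(\zeta,2^i)=0$ unless $i=0$;
\item[(c)] $\Psi\ge-e^{Cm^2}$, and for every $k\ge0$, with $C_k$ independent of
$m$,
$$|D^k\Psi(x)|\le C_k\exp(kL^5+Cm^2)\log(3+|x|),\qquad x\in\C^2 .$$
\end{itemize}
\end{lemma}

\begin{proof}
Choose $M=e^{Cm^2}$ larger than $\max_{|z|\le4R}|p|$. Put
$$a(\zeta)=\log|\zeta|+L^{-2}\sum_{0<|i|\le L}\log|\zeta-2^i|$$
and consider the plurisubharmonic function
$$\Theta(z,y)=M\Big(a(z)+a(y)+L^{-2}\log|z-1|
+\log\big(|y-1|+|z/(2R)|^L\big)+5\Big).$$
Let $B=\{|z|<3R,\ |y-1|<\frac14\}$, and define
$$\Psi_0=\max(p(z),\Theta)\ \text{ on }B,\qquad
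\Psi_0=\max(0,\Theta)\ \text{ off }B .$$

We claim that $\Psi_0$ is plurisubharmonic. Let $(z,y)\in\partial B$. If $z$ is
not in the support of $p$, the two formulas agree nearby. If it is, then by (iii)
we have $|z|\ge\frac23$, all the distances $|z-2^i|$ are at least $e^{-m^4}$, and
all but one of them are at least $\frac16$. Since $L^2=m^6$, this gives
$$a(z)+L^{-2}\log|z-1|\ge-1 .$$
Also $a(y)\ge-1$, and $\log(|y-1|+|z/(2R)|^L)\ge-2$ on $\partial B$. Hence
$\Theta(z,y)\ge M$. As $\Theta$ is continuous at this point, $\Psi_0=\Theta$
nearby. The claim follows. Moreover,
\begin{equation}\label{size}
-M\le\Psi_0(x)\le CML\log(3+|x|).
\end{equation}

Let $\omega=\exp(-L^5)$. For $|\zeta|\le2^{2L}$ every term $\log|\zeta-2^i|$ in
$a$ is at most $2L+1$, so $a(\zeta)\le\log|\zeta|+C$. We obtain $\Theta\le-M$ on
each of the following sets.
\begin{enumerate}
\item The set $|z|\le R+\omega$, $|y-1|\le\omega$. Here
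$$\Theta/M\le Cm+\log\big(\omega+(3/4)^L\big).$$
\item The part of $\{|z|,|y|\le2^{2L}\}$ where $|z-2^i|\le\omega$ for some
$|i|\le L$, or $|y-2^i|\le\omega$ for some $0<|i|\le L$. Here
$$\Theta/M\le CL^2+L^{-2}\log\omega=CL^2-L^3 .$$
\item The part of $\{|z|,|y|\le2R\}$ where $\min(|z|,|y|)\le2^{-L}$. Here
$$\Theta/M\le Cm-L\log2 .$$
\end{enumerate}
On the first set $\Psi_0=p(z)$. A point of the second or third set either lies
off $B$ or has $p(z)=0$, by (iii). So $\Psi_0=0$ on those two sets.

Let $\Psi$ be the convolution of $\Psi_0$ with a standard radial mollifier
supported in the ball of radius $\omega$. This operation preserves $\re h(z)$, so
(a) follows from (ii) and the first set. Property (b) follows from the second set
when $|i|\le L$, and from the third when $i<-L$. Finally, (c) follows from
\eqref{size}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{K}]
\emph{Step 1: a smooth plurisubharmonic function on $\C^2$.}
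Fix a large $j_0$. For $j\ge j_0$ let $m_j$ be the least integer with
$2^{m_j}\ge j^2$, put $L_j=m_j^3$, and let $h_j,\Psi_j$ be the functions of
Lemmas \ref{well} and \ref{block} for $m=m_j$. Define
$$\delta_{j_0}=1,\qquad\delta_{j+1}=\frac{\delta_j}{\sqrt{m_j}},\qquad
\eta_j=\frac{\delta_j-\delta_{j+1}}{L_j},$$
and
$$\phi=\sum_{l\ge j_0}\phi_l,\qquad\phi_l(x)=\eta_l\Psi_l(2^lx).$$
Since $m_l\to+\infty$, the sequence $\delta_l$ tends to zero faster than any
geometric sequence. Since $m_l=O(\log l)$, property (c) gives
$$|D^k\phi_l|\le\delta_l\,2^{kl}e^{o(l)}$$
on every compact set, for each fixed $k$. So the series converges with all its
derivatives, and $\phi$ is smooth and plurisubharmonic. By (c) it is also bounded
below.

\smallskip\noindent\emph{Step 2: its values on the staircase.}
Consider the discs
\begin{align*}
H_j&=\{(z,2^{-j}):|z|<j^22^{-j}\},\\
V_j&=\{(2^{-j},y):|y|<j^22^{-j}\},
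\end{align*}
which lie in the unit ball. The sequence $j^22^{-j}$ is decreasing for
$j\ge j_0$, so
$$j^22^{l-j}\le2^{m_l}\max(1,2^{l-j})\qquad\text{for all }j,l\ge j_0 .$$
Apply (b) with $i=l-j$. If $l-j\le L_l$, then $\phi_l=0$ on $V_j$, and
$\phi_l=0$ on $H_j$ unless $l=j$. Letting $j\to+\infty$ we see that
$\phi_l(0)=0$ for every $l$. Thus $\phi(0)=0$.

Suppose instead that $l-j>L_l$. Since $\delta_{i+1}\le\delta_i/4$ for all $i$,
$$\delta_l\le4^{1-(l-j)}\delta_{j+1}\le4\cdot2^{-m_l^3}\,2^{-(l-j)}\delta_{j+1}.$$
By (c), on the unit ball we then have
$$|\phi_l|\le\delta_le^{Cm_l^2}\le\tfrac12\,2^{-(l-j)}\delta_{j+1},$$
provided $j_0$ is large. These terms add up to at most $\delta_{j+1}/2$. Hence
\begin{equation}\label{vert}
\phi<\delta_j\quad\text{on }V_j .
\end{equation}
On $H_j$ we must add the term $l=j$. We use (a), together with
$$Cm_j^2\eta_j\le C\delta_j/m_j=C\delta_{j+1}/\sqrt{m_j}<\delta_{j+1}/2,$$
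and obtain
\begin{equation}\label{hor}
\phi(z,2^{-j})<\eta_j\re h_j(2^jz)+\delta_{j+1}\quad\text{on }H_j .
\end{equation}

\smallskip\noindent\emph{Step 3: the chain.}
In $\C^3$, with coordinates $(z,y,s)$, consider the analytic discs
\begin{align*}
z&\mapsto\big(z,\ 2^{-j},\ -\eta_jh_j(2^jz)-\delta_{j+1}\big),
&&|z|<j^22^{-j},\\
y&\mapsto\big(2^{-j-1},\ y,\ -\delta_{j+1}\big),
&&|y|<(j+1)^22^{-j-1}.
\end{align*}
By \eqref{hor} and \eqref{vert} both lie in $\{\re s+\phi<0\}$. By Lemma
\ref{well}(ii) they lie in the unit ball when $j$ is large. Put
$$x_j=(2^{-j},2^{-j},-\delta_j),\qquad x_j'=(2^{-j-1},2^{-j},-\delta_{j+1}).$$
Since $h_j(1)=L_j$ and $h_j(\frac12)=0$, the first disc maps $2^{-j}$ to $x_j$
and $2^{-j-1}$ to $x_j'$. The second maps $2^{-j}$ to $x_j'$ and $2^{-j-1}$ to
$x_{j+1}$. In each disc the Poincar\'e distance between the two parameters is at
most $Cj^{-2}$.

\smallskip\noindent\emph{Step 4: the domain.}
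Regard $\C^3$ as a coordinate subspace of $\C^n$, and write $Z$ for a point of
$\C^n$. Let $\kappa$ be a smooth convex function which is zero on $(-\infty,1]$
and positive on $(1,+\infty)$. For $\tau>0$ the function
$$\rho(Z)=\re s+\phi(z,y)+\tau\kappa(|Z|^2)$$
is smooth and plurisubharmonic, and tends to $+\infty$ as $|Z|\to+\infty$. For
$|Z|\le1$ we have $\partial\rho/\partial s=\frac12$. For $|Z|>1$ the zero set of
$\rho$ is the level set at $\tau$ of the smooth function
$-(\re s+\phi)/\kappa(|Z|^2)$. By Sard's theorem we can therefore choose $\tau$
so that $d\rho\ne0$ on $\{\rho=0\}$.

For large $j$ the discs of Step 3 form a connected subset of $\{\rho<0\}$. Let
$\Omega$ be the component containing them. It is a bounded pseudoconvex domain
with $C^\infty$ boundary and plurisubharmonic defining function $\rho$, and
$$k_\Omega(x_j,x_{j+1})\le Cj^{-2}\quad\text{for large }j .$$
Thus $(x_j)$ is a Cauchy sequence for $k_\Omega$. In $\C^n$ it converges to $0$,
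and $\rho(0)=0$, so it has no limit in $\Omega$. Since $k_\Omega$ induces the
usual topology on a bounded domain, $\Omega$ is not complete.
\end{proof}

\end{document}
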